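\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\mfe}{\mathfrak{e}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mre}{\mathrm{e}}
\newcommand{\mrd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title{Coarsening for the Allen--Cahn equation\\ with random initial data}
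\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the lower bound in the Lifshitz--Allen--Cahn growth law, up to logarithmic factors, for the Allen--Cahn equation on $\R^2$ and $\R^3$ with unbiased random initial data of finite range. For all times $t$ outside a set of density zero, the correlation length is at least $t^{1/2}(\log t)^{-C}$, and a ball of radius $t^{1/2}(\log t)^{-6}$ lies in a single phase with probability at least $(\log t)^{-C}$. There is no small parameter: the equation and the law of the data are fixed while $t\to\infty$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the Allen--Cahn equation
\begin{align}
\partial_t u&=\Delta u+2u(1-u^2) &&\text{on }(0,\infty)\times\R^d\;,\label{eq:AC}\\
u(0,\cdot)&=u_0 &&\text{on }\R^d\;,\label{eq:ic}
\end{align}
where $d\in\{2,3\}$, $\sup|u_0|<1$, and $u$ is the unique bounded solution. The constants $\pm1$ are the two stable phases. The factor $2$, which can be removed by scaling, makes $\tanh(x_1)$ a stationary solution. We study the behaviour of $u$ as $t\to\infty$ when $u_0$ is disordered and favours neither phase.

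\paragraph{Scaling.}
One expects space to split into domains in which $u\approx\pm1$, whose boundaries move by mean curvature. A domain of size $L$ then lives for a time of order $L^2$. This suggests that the typical size of a domain at time $t$ is
\begin{equation}\label{eq:LAC}
L(t)\approx t^{1/2}\;.
\end{equation}
This prediction is due to Lifshitz \cite{Lifshitz} and Allen--Cahn \cite{AC}, and is the basic growth law for phase ordering without a conservation law \cite{Bray}.

No lower bound of this kind holds for all initial data. Equation \eqref{eq:AC} has non-constant periodic stationary solutions, which never coarsen. Parallel stripes move at a speed that is exponentially small in their width \cite{CP}. The heuristic argument also overlooks the fact that, for $d=3$, an interface can be strongly curved and yet have zero mean curvature. A proof that domains grow at the rate \eqref{eq:LAC} has to show that a typical solution is not held up by such configurations, at any stage of its evolution.

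\paragraph{Random data.}
We take $u_0$ to be an interpolation of independent random variables on $\Z^d$. As is customary, we measure the size of the domains through the structure factor at zero wave number, that is, we define the correlation length $L(t)$ by
\begin{equation}\label{eq:L}
L(t)^d=\int_{[0,1]^d}\int_{\R^d}\E\big[u(t,x)u(t,y)\big]\,\mrd y\,\mrd x\;.
\end{equation}
For our data the integrand is non-negative, by Harris' inequality.

\paragraph{Main result.}
Let $\CG$ be the group of signed permutations of the coordinates of $\R^d$.

\begin{assumption}\label{ass:data}
The initial condition is
\[
u_0(x)=\sum_{k\in\Z^d}\xi_k\,\phi(x-k)\;.
\]
Here $\phi\ge0$ is measurable, compactly supported and $\CG$-invariant, and $\sum_k\phi(\cdot-k)=1$ almost everywhere. The variables $\xi_k$ are independent and identically distributed, with a bounded even density whose support is a compact subset of $(-1,1)$.
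\end{assumption}

For example, $u_0$ may take independent values, uniform in $[-a,a]$, on the unit cubes centred at the points of $\Z^d$, for any $a\in(0,1)$.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and let Assumption~\ref{ass:data} hold. There exist $C<\infty$ and a set $\CT\subset[3,\infty)$, with
\[
\big|[T,2T]\setminus\CT\big|\le\frac{CT}{\log T}\qquad\text{for all }T\ge2\;,
\]
such that, for every $t\in\CT$,
\begin{equation}\label{eq:pure}
\P\Big(u(t,x)\ge1-t^{-1/3}\ \text{ for all }|x|\le t^{1/2}(\log t)^{-6}\Big)\ge(\log t)^{-C}
\end{equation}
and
\begin{equation}\label{eq:Llower}
L(t)\ge t^{1/2}(\log t)^{-C}\;.
\end{equation}
\end{theorem}

Theorem~\ref{thm:main} gives the lower bound in \eqref{eq:LAC} with the predicted exponent. We know of no earlier proof, for a fixed law of disordered unbiased data, that the domains of \eqref{eq:AC} grow like any positive power of $t$.

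\begin{remark}
We do not prove a matching upper bound on $L(t)$, nor that the mean energy density decays like $t^{-1/2}$. In particular, we do not exclude that stacks of nearly parallel interfaces coexist with the large domains in \eqref{eq:pure}. We have not optimised the powers of the logarithm. The restriction $d\le3$ is needed in Lemmas~\ref{lem:shell} and~\ref{lem:extract}, where $L^2$ bounds on a hypersurface are turned into pointwise bounds.
\end{remark}

\subsection{Method of proof}

The proof is organised around \emph{walls}. A wall is a nearly flat piece of hypersurface, of diameter almost $t^{1/2}$, on which $u$ is close to $1$ in an integral sense. It may lie in a layer of the positive phase whose thickness is only of order $\log t$.

In Section~\ref{sec:det} we show that a bounded number of suitably placed walls forces a large ball into the positive phase. A single wall can be eroded quickly from its edge, so we first join walls into closed surfaces. A maximum principle with a doubled spatial variable shows that $u$ stays close to $1$ along the mean curvature flow of such a surface. Several of these flows bound a smaller cell which hardly moves, and the negative phase inside the cell collapses.

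In Section~\ref{sec:prob} we show that walls are likely. Let $v>0$ be the derivative of $u$ with respect to a constant shift of $u_0$. It can grow exponentially in time, but for random data its expectation grows only polynomially. On the other hand, the identity \eqref{eq:key} shows that curved interfaces and nearby pairs of interfaces both make $\log v$ increase. Thus at most times most of the energy is carried by flat, well separated interfaces, and next to one of them we find a wall. We need no bound on the number of interfaces and no convergence to a sharp interface limit.

The presence of a wall is an increasing event. In Section~\ref{sec:proof} we use Harris' inequality to obtain all the required walls at once.

\subsection{Related works and motivations}

The physics literature on \eqref{eq:LAC} is surveyed in \cite{Bray}; see also the Gaussian closure of Ohta--Jasnow--Kawasaki \cite{OJK}. The main rigorous approach to coarsening rates is that of Kohn--Otto \cite{KO}, who proved time-averaged upper bounds on the growth of domains for Cahn--Hilliard models. Their bounds are deterministic, and the examples above show why a bound in the other direction cannot be. Like theirs, our result does not apply at every single time.

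The closest work on random data is that of Hairer--L\^e--Rosati \cite{HLR}. They start the Allen--Cahn equation from a Gaussian field of vanishing size, and show that fronts form on the nodal set of the Bargmann--Fock field and then move by mean curvature. Gabriel--Rosati--Zygouras \cite{GRZ} treat weakly critical white noise data for $d=2$. These results concern a limit in the law of the data, with time bounded in the natural rescaled units. They do not give a rate as $t\to\infty$ for a fixed law.

Several of our tools have classical antecedents. The bound \eqref{eq:modica} is a parabolic form of Modica's estimate \cite{Modica}; compare Ilmanen \cite{Ilmanen}. Controlling curvature through the logarithm of a positive Jacobi field is standard for stable minimal surfaces \cite{FCS}, and the corresponding inequality for stable solutions of the stationary Allen--Cahn equation is due to Sternberg--Zumbrun \cite{SZ}. The identity \eqref{eq:key} is a time-dependent relative of these. The use of monotonicity and a bounded density in Lemma~\ref{lem:response} is as in Wegner's estimate \cite{Wegner}. The extraction of a graph from an $L^2$ curvature bound is an elementary version of a step in \cite{Simon}. Barriers built from mean curvature flow go back to \cite{Chen,ESS}, and two-point maximum principles along the flow appear in \cite{Andrews}. Gluing increasing events into circuits is Harris' idea from percolation \cite{Harris}.

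\subsection{Notations and preliminaries}\label{sec:notation}

\textbf{Sets.}
We write $B_\rho(x)$ for the open ball of radius $\rho$ about $x$, and $B_\rho=B_\rho(0)$. For a unit vector $\theta$, we set $B^\theta_\rho=B_\rho\cap\theta^\perp$. We fix a smooth probability density $\chi$ supported in $B_1$.

\medskip\noindent
\textbf{Parameters.}
Throughout, $T$ is sufficiently large, and
\[
\Lambda=\log T\;,\qquad R=T^{1/2}\Lambda^{-5}\;,\qquad r=R/1000\;,\qquad\eta=10^{-6}\;.
\]
The constants implied by $\lesssim$, and the threshold for $T$, depend only on $d$, $\chi$, $\phi$ and the law of $\xi_0$.

\medskip\noindent
\textbf{Auxiliary functions.}
To a solution $u$ we associate
\begin{gather*}
\sigma=\operatorname{artanh}u\;,\qquad\psi=1-u^2\;,\qquad Z=\mre^{-2\sigma}=\frac{1-u}{1+u}\;,\\
\mfe=\tfrac12\big(|\nabla u|^2+\psi^2\big)\;,\qquad N=\psi\,\nabla^2\sigma\;,\qquad Y=\psi\,\big(|\nabla\sigma|^2-1\big)\;.
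\end{gather*}
Thus $\mfe$ is the energy density, and $N$ and $Y$ vanish for a single flat interface. Let $v$ solve
\begin{equation}\label{eq:lin}
\partial_tv=\Delta v+(2-6u^2)v\;,\qquad v(0,\cdot)=1\;,
\end{equation}
so that $\mre^{-4t}\le v\le\mre^{2t}$, and put
\[
\ell=5+\log(v/\psi)\;.
\]

By parabolic regularity, each derivative of $u$ is bounded on $[1,\infty)\times\R^d$ by a constant independent of $u_0$. By comparison with spatially constant solutions, $\psi$ is bounded away from zero on bounded time intervals. Hence all the functions above have bounded derivatives on $I\times\R^d$ for compact $I\subset(0,\infty)$. This justifies the maximum principles and integrations by parts below.

We show in Lemma~\ref{lem:apriori} that
\begin{equation}\label{eq:modica}
-\psi\le Y\le2\mre^{-2t}\quad\text{and}\quad\ell\ge0\qquad\text{for }t\ge1\;.
\end{equation}
Let $\hat\sigma=\max\{-T/2,\min\{\sigma,T/2\}\}$. Since $\psi\ge\mre^{-2|\sigma|}$, it follows from \eqref{eq:modica} that $\hat\sigma(t,\cdot)$ is $(1+\mre^{-T})$-Lipschitz for $t\ge T$. Its oscillation is at most $T$, so
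\begin{equation}\label{eq:lip}
|\hat\sigma(t,x)-\hat\sigma(t,y)|\le|x-y|+1\qquad\text{for }t\ge T\;.
\end{equation}

\medskip\noindent
\textbf{Probability.}
By the comparison principle, $u(t,x)$ is non-decreasing in each $\xi_k$. The law of $u$ is invariant under $\CG$, under translations by $\Z^d$, and under $u\mapsto-u$. Harris' inequality \cite{Harris} states that two bounded non-decreasing measurable functions of independent real random variables have non-negative covariance.

\section{Deterministic barriers}\label{sec:det}

In this section $u$ is any solution of \eqref{eq:AC}--\eqref{eq:ic} with $\sup|u_0|<1$, and $t\in[T,2T]$.

\begin{definition}[Walls]\label{def:wall}
Let $\theta$ be a unit vector and $k\in\Z^d$. We say that $u(t)$ has a \emph{$(\theta,k)$-wall} if there is an $\eta$-Lipschitz function $g\colon B^\theta_{10R}\to\R$ such that $|g(0)|\le\eta R$ and
\[
\int_{B^\theta_{10R}}Z\big(t,k+y+g(y)\theta\big)^2\,\mrd y\le R^{d-3}\Lambda^{-2}\;.
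\]
The wall itself is the graph $\{k+y+g(y)\theta:y\in B^\theta_{10R}\}$.
\end{definition}

Fix a unit vector $\theta$, and let $\theta_1,\dots,\theta_J$, with $J=|\CG|$, be its images under $\CG$. This list is invariant under a change of sign, and $\sum_j(x\cdot\theta_j)^2=J|x|^2/d$. Therefore
\begin{equation}\label{eq:span}
|x|/\sqrt3\le\max_j\,x\cdot\theta_j\le|x|\;.
\end{equation}
Put $m_i=-(R-r)\theta_i$ and choose $k_{ij}\in\Z^d$ with $|k_{ij}-m_i-R\theta_j|\le1$.

\begin{theorem}[Walls create a domain]\label{thm:det}
Suppose that $u(t)$ has a $(\theta_j,k_{ij})$-wall for all $1\le i,j\le J$. Then
\[
u(t+25r^2,x)\ge1-1/r\qquad\text{for all }x\in B_{r/2}\;.
\]
\end{theorem}

The proof uses two lemmas. We work with $Z$, which by Lemma~\ref{lem:identities} solves
\begin{equation}\label{eq:Z}
(\partial_t-\Delta+4)Z=\frac{8}{1+Z}\Big(Z^2-\frac14|\nabla Z|^2\Big)\;.
\end{equation}
For functions on a mean curvature flow $(\Gamma_s)$, we write $\partial_s$ for the derivative along the normal motion, and $\nu$ for the outer unit normal.

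\begin{lemma}\label{lem:barrier}
Let $(\Gamma_s)_{s\in[0,S]}$ be a smooth mean curvature flow of closed hypersurfaces. Let $z>0$ be continuous on the flow, and a smooth solution of $(\partial_s-\Delta_{\Gamma_s})z=0$ for $s>0$. Suppose that, for some $\eps\in(0,10^{-3})$,
\[
z^2\le\frac{\eps}{1+s}\qquad\text{and}\qquad(1+S)^{256\eps}\le2\;.
\]
Let $\tilde u$ be a solution of \eqref{eq:AC} whose initial value is continuous and has supremum norm less than $1$. Put $\tilde Z=(1-\tilde u)/(1+\tilde u)$, and suppose that
\[
\tilde Z(0,y+\zeta)\le z(0,y)\cosh(2|\zeta|)\qquad\text{for all }y\in\Gamma_0,\ \zeta\in\R^d\;.
\]
Then $\tilde Z(s,y)\le3\sqrt{\eps/(1+s)}$ for all $s\in[0,S]$ and $y\in\Gamma_s$.
\end{lemma}

\begin{proof}
Let $\alpha(s)=(1+s)^{256\eps}$ and $\beta(s)=16\eps/(1+s)$, so that $\alpha\le2$ and $\alpha'=16\alpha\beta$. For $y\in\Gamma_s$ and $\zeta\in\R^d$, set
\[
\Psi(s,y,\zeta)=\tilde Z(s,y+\zeta)-\alpha(s)z(s,y)\cosh(2|\zeta|)-\beta(s)\;.
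\]
We show that $\Psi<0$; the lemma is then the case $\zeta=0$.

We have $\Psi<0$ at $s=0$. We also have $\Psi<0$ for large $|\zeta|$, uniformly in $s$ and $y$, because $\tilde Z$ is bounded and $z$ is bounded away from zero. If the claim fails, there is thus a first time $s>0$ at which $\Psi$ vanishes, say at $(y,\zeta)$.

The function $\cosh(2|\zeta|)$ is smooth, and its Hessian is at most $4\cosh(2|\zeta|)$ times the identity. Write $c=\cosh(2|\zeta|)$. Maximality in $\zeta$ gives, at the point $(s,y+\zeta)$,
\[
\tilde Z=\alpha zc+\beta\;,\qquad|\nabla\tilde Z|=2\alpha z\sinh(2|\zeta|)\;,\qquad\nabla^2\tilde Z(\nu,\nu)\le4\alpha zc\;.
\]
In particular,
\[
\tilde Z^2-\tfrac14|\nabla\tilde Z|^2=\alpha^2z^2+2\alpha\beta zc+\beta^2>0\;.
\]
For fixed $\zeta$, the surfaces $\Gamma_s+\zeta$ move by mean curvature. By \eqref{eq:restrict} and \eqref{eq:Z},
\begin{align*}
(\partial_s-\Delta_{\Gamma_s})\big[\tilde Z(s,y+\zeta)\big]
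&=(\partial_s-\Delta)\tilde Z+\nabla^2\tilde Z(\nu,\nu)\\
&\le-4\beta+8\big(\alpha^2z^2+2\alpha\beta zc+\beta^2\big)\;.
\end{align*}
Maximality in $(s,y)$ now yields
\[
0\le(\partial_s-\Delta_{\Gamma_s})\Psi\le(16\alpha\beta-\alpha')zc+8\alpha^2z^2+8\beta^2-4\beta-\beta'\;.
\]
The first term on the right is zero. Moreover $8\alpha^2z^2\le2\beta$, $8\beta^2<\beta$ and $-\beta'\le\beta$. The right-hand side is therefore negative, a contradiction.
\end{proof}

\begin{lemma}\label{lem:shell}
Let $m\in\R^d$. Suppose that, for each $1\le j\le J$, $u(t)$ has a $(\theta_j,k_j)$-wall with $|k_j-m-R\theta_j|\le1$. Then there are bounded open sets $\Omega_s$, $s\in[0,R^2/32]$, whose boundaries form a smooth mean curvature flow, such that
\begin{equation}\label{eq:sandwich}
B_{(1-11\eta)R-5s/R}(m)\subset\Omega_s\subset\Big\{x:\max_j\,(x-m)\cdot\theta_j<(1+11\eta)R\Big\}
\end{equation}
and
\begin{equation}\label{eq:shell}
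1-u(t+s,\cdot)\lesssim\Lambda^{-1}(1+s)^{-1/2}\qquad\text{on }\partial\Omega_s\;.
\end{equation}
\end{lemma}

\begin{proof}
The lattice plays no role here, so we may assume that $m=0$.

\medskip\noindent
\textbf{Step 1: the initial surface.}
Let $g_j$ be the function defining the $j$-th wall, and let $\pi_j$ be the orthogonal projection onto $\theta_j^\perp$. On $B_{8R}$, put
\[
\Phi_j(x)=(x-k_j)\cdot\theta_j-g_j\big(\pi_j(x-k_j)\big)\;,\qquad\Phi=\max_j\Phi_j\;.
\]
Then $|\Phi_j(x)-(x\cdot\theta_j-R)|\le10\eta R$, and $|\nabla\Phi_j-\theta_j|\le\eta$ almost everywhere. Let
\[
\Omega_0=\{x\in B_{7R}:\chi*\Phi(x)<0\}\;,\qquad\Gamma_0=\{x\in B_{7R}:\chi*\Phi(x)=0\}\;.
\]
Since $|\chi*\Phi-\Phi|\le2$, the inclusions \eqref{eq:sandwich} hold for $s=0$, and $\Gamma_0\subset B_{2R}$ by \eqref{eq:span}.

Let $x\in\Gamma_0$. For almost every $x'\in B_1(x)$, there is $j$ with $\nabla\Phi(x')=\nabla\Phi_j(x')$ and $\Phi_j(x')=\Phi(x')\ge-4$. For this $j$ we have $x\cdot\theta_j\ge(1-11\eta)R$, hence $x\cdot\nabla\Phi(x')\ge(1-13\eta)R$. Averaging over $x'$ and using $|\nabla\Phi|\le1+\eta$, we see that $\Gamma_0=\partial\Omega_0$ is a smooth radial graph with $x\cdot\nu\ge R/2$.

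By Lemma~\ref{lem:star}, its mean curvature flow $\Gamma_s=\partial\Omega_s$ is smooth for $s\le R^2/32$. Comparison with shrinking spheres and with hyperplanes gives \eqref{eq:sandwich}.

\medskip\noindent
\textbf{Step 2: the function $z$.}
Let $\hat Z=\mre^{-2\hat\sigma(t,\cdot)}$, so that $\hat Z\le Z(t,\cdot)+\mre^{-T}$. Every $x\in\Gamma_0$ is within distance $2$ of one of the walls $W_1,\dots,W_J$, because $|\Phi(x)|\le2$. By \eqref{eq:lip},
\[
\hat Z(x)^2\lesssim\sum_j\int_{W_j\cap B_4(x)}\hat Z^2\;.
\]
Since $\Gamma_0$ is a radial graph with $x\cdot\nu\ge|x|/4$, its area in any ball of radius $4$ is $\lesssim1$. Definition~\ref{def:wall} thus gives
\[
\sup_{\Gamma_0}\hat Z^2+\int_{\Gamma_0}\hat Z^2\lesssim R^{d-3}\Lambda^{-2}\;.
\]
Let $z$ solve $(\partial_s-\Delta_{\Gamma_s})z=0$ with $z(0,\cdot)=15\hat Z$ on $\Gamma_0$. The maximum principle, and \eqref{eq:huisken} applied to $z^2$, imply
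\[
z^2\lesssim R^{d-3}\Lambda^{-2}\min\{1,s^{-(d-1)/2}\}\;.
\]
As $d\in\{2,3\}$ and $s\le R^2$, we obtain $z^2\le\eps/(1+s)$ for some $\eps\lesssim\Lambda^{-2}$. Note that $(1+R^2)^{256\eps}\le2$ for large $T$.

\medskip\noindent
\textbf{Step 3: comparison.}
Let $\tilde u$ solve \eqref{eq:AC} with initial value $\tanh\hat\sigma(t,\cdot)$. By \eqref{eq:lip},
\[
\hat Z(y+\zeta)\le\mre^{2|\zeta|+2}\hat Z(y)\le15\hat Z(y)\cosh(2|\zeta|)\;.
\]
Lemma~\ref{lem:barrier} therefore gives $1-\tilde u\le2\tilde Z\lesssim\Lambda^{-1}(1+s)^{-1/2}$ on $\Gamma_s$. Finally, $|u(t,\cdot)-\tilde u(0,\cdot)|\le2\mre^{-T}$, and the derivative of the non-linearity is at most $2$. Hence $|u(t+s,\cdot)-\tilde u(s,\cdot)|\le2\mre^{2s-T}\le\mre^{-T/2}$, and \eqref{eq:shell} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Apply Lemma~\ref{lem:shell} with $m=m_i$ to obtain sets $\Omega^i_s$, and let $U_s=\bigcap_i\Omega^i_s$. For $s\le25r^2$ we have $5s/R\le r/8$, and $11\eta R=0.011\,r$. Since $|m_i|=R-r$, it follows from \eqref{eq:sandwich} that
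\[
B_{r/2}\subset\Omega^i_s\subset\{x:x\cdot\theta_i<1.011\,r\}\;.
\]
By \eqref{eq:span}, we get $B_{r/2}\subset U_s\subset B_{2r}$. Put $\delta=1/(32r)$. Since $\partial U_s\subset\bigcup_i\partial\Omega^i_s$, the bound \eqref{eq:shell} shows that, for large $T$,
\[
Z(t+s,\cdot)<\delta\quad\text{on }\partial U_s\;,\qquad s\in[r^2,25r^2]\;.
\]

We compare $Z(t+s,\cdot)$ on $U_s$ with
\[
\bar Z=Z_1+\delta\;,\qquad Z_1(s,x)=\mre^{2(\varrho(s)-|x|)}\;,\qquad\varrho(s)=5r-\frac{s-r^2}{4r}\;.
\]
Every point of $U_s$ is within distance $2r$ of $\partial U_s$, where $\sigma\ge0$. So \eqref{eq:lip} gives $Z\le\mre^{4r+2}<\mre^{6r}\le\bar Z$ on $U_s$ at $s=r^2$.

Suppose that $Z-\bar Z$ first vanishes at a time $s\in(r^2,25r^2]$, at a point $x$ in the closure of $U_s$. Then $x\notin\partial U_s$. Also $x\ne0$, because $Z$ is smooth and $\bar Z$ has a conical peak at the origin. At $(s,x)$ the two functions have the same value and gradient, so by \eqref{eq:Z}
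\[
(\partial_s-\Delta+4)Z\le16\delta Z_1+8\delta^2<\frac{Z_1}{2r}+4\delta\;.
\]
On the other hand, since $d\ge2$ and $|x|\le2r$,
\[
(\partial_s-\Delta+4)\bar Z=\Big(-\frac1{2r}+\frac{2(d-1)}{|x|}\Big)Z_1+4\delta\ge\frac{Z_1}{2r}+4\delta\;.
\]
This is impossible at a first point of contact. Hence $Z<\bar Z$ on $U_s$ at $s=25r^2$. At that time $\varrho=-r$, so $1-u\le2Z\le2(\mre^{-2r}+\delta)\le1/r$ on $B_{r/2}$.
\end{proof}

\section{Probabilistic estimates}\label{sec:prob}

Let $W_t(\theta,k)$ be the event that $u(t)$ has a $(\theta,k)$-wall. It is measurable: by the Arzel\`a--Ascoli theorem, having a wall is a closed condition for locally uniform convergence.

\begin{theorem}[Walls are likely]\label{thm:walls}
Let Assumption~\ref{ass:data} hold. For all $t\in[T,2T]$ outside a set of measure $\lesssim T/\Lambda$, there is a deterministic unit vector $\theta$ such that
\[
\P\big(W_t(\theta,0)\big)\gtrsim\Lambda^{-6d}\;.
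\]
\end{theorem}

We deduce this from three lemmas. Only the first one uses the randomness of $u_0$.

\begin{lemma}\label{lem:response}
Under Assumption~\ref{ass:data}, the bound
\begin{equation}\label{eq:response}
v\le T^8\qquad\text{on }[T,2T]\times B_T
\end{equation}
fails with probability $\lesssim1/T$.
\end{lemma}

\begin{proof}
The derivative $v_k=\partial u/\partial\xi_k$ solves the equation in \eqref{eq:lin} with initial value $\phi(\cdot-k)$. Hence
\[
0\le v_k\le\mre^{2t}\mre^{t\Delta}\phi(\cdot-k)\;,\qquad\sum_kv_k=v\;.
\]
Let $p$ be the density of $\xi_k$, supported in $[-a,a]$. With all other variables fixed,
\[
\int_{-a}^av_k(t,x)\,p(\xi_k)\,\mrd\xi_k\le\|p\|_\infty\int_{-a}^a\frac{\partial u(t,x)}{\partial\xi_k}\,\mrd\xi_k\le2\|p\|_\infty\;.
\]
So $\E v_k(t,x)\lesssim1$. Let $t\ge1$. The indices $k$ for which $\phi(\cdot-k)$ vanishes on $B_{4t}(x)$ contribute to $v(t,x)$ at most
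\[
\mre^{2t}\int_{|y|\ge4t}(4\pi t)^{-d/2}\mre^{-|y|^2/4t}\,\mrd y\lesssim1\;.
\]
There are $\lesssim t^d$ other indices, and thus $\E v(t,x)\lesssim t^d$.

Now let $n\ge1$ be an integer and $k\in\Z^d$. For $t\in[n+1,n+2]$ and $x\in k+[0,1]^d$,
\[
v(t,x)\le\mre^4\big(\mre^{(t-n)\Delta}v(n,\cdot)\big)(x)\lesssim\int\mre^{-|k-y|}v(n,y)\,\mrd y\;.
\]
Summing over $n$ and $k$, we find that the supremum of $v$ over $[T,2T]\times B_T$ has expectation $\lesssim T^{2d+1}\le T^7$. Markov's inequality concludes the proof.
\end{proof}

Let $\omega(x)=\mre^{-|x|/\sqrt T}$, so that $|\nabla\omega|=T^{-1/2}\omega$, and define
\[
\CE(t)=\int\omega\,\mfe\,\mrd x\;,\qquad\CQ(t)=\int\omega\big(|N|^2+Y^2+(\partial_tu)^2\big)\,\mrd x\;.
\]

\begin{lemma}\label{lem:flat}
Suppose that \eqref{eq:response} holds. Then
\begin{equation}\label{eq:flat}
\CQ(t)\le\frac{\Lambda^4}{T}\big(\CE(t)+T^{-3}\big)
\end{equation}
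for all $t\in[T,2T]$ outside a set of measure $\lesssim T/\Lambda$.
\end{lemma}

\begin{proof}
The energy identity \eqref{eq:energy} and the bound $|\nabla u|^2\le2\mfe$ give
\begin{equation}\label{eq:dissip}
\CE'\le-\frac12\int\omega(\partial_tu)^2+\frac{\CE}{T}\;.
\end{equation}
In particular, $\tilde\CE(t)=\mre^{-t/T}\CE(t)+T^{-3}$ is non-increasing. Fix $[t_1,t_2]\subset[T,2T]$, and write
\[
\langle f\rangle=\int_{t_1}^{t_2}\!\!\int\omega f\,\mrd x\,\mrd t\;,\qquad M=\Lambda\,\tilde\CE(t_1)\;.
\]
We first prove that
\begin{equation}\label{eq:QM}
\int_{t_1}^{t_2}\CQ(t)\,\mrd t\lesssim M\;.
\end{equation}

\medskip\noindent
\textbf{Step 1: terms containing $\ell$.}
The function $\psi$ is non-negative and has bounded second derivatives in $(t,x)$ for $t\ge1$. By Taylor's formula, $|\nabla\psi|^2+(\partial_t\psi)^2\lesssim\psi$ for $t\ge2$. Considering separately $|u|\le\frac12$ and $|u|>\frac12$, we deduce that $\mfe+(\partial_tu)^2\lesssim\psi$.

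Where $|x|<T$ and $\psi\ge T^{-20}$, we have $0\le\ell\lesssim\Lambda$ by \eqref{eq:response}. Everywhere, we have $0\le\ell\le5+4T+\log(1/\psi)$, and so $\ell\,(\mfe+(\partial_tu)^2)\lesssim T\psi^{1/2}$. The integral of $T\psi^{1/2}\omega$ over $\{|x|\ge T\}\cup\{\psi<T^{-20}\}$ is $\lesssim T^{-7}$ at each time. Together with \eqref{eq:dissip}, this shows that
\begin{equation}\label{eq:ell}
\sup_{[t_1,t_2]}\int\omega(1+\ell)\,\mfe\,\mrd x+\Big\langle(1+\ell)\Big(\frac{\mfe}{T}+(\partial_tu)^2\Big)\Big\rangle\lesssim M\;.
\end{equation}

\medskip\noindent
\textbf{Step 2: the main identity.}
By Lemma~\ref{lem:identities},
\begin{equation}\label{eq:key}
\begin{split}
\partial_t\big(\mfe\,\ell-\tfrac12\psi Y\big)
&=\mfe|\nabla\ell|^2+|N|^2-N\nabla u\cdot\nabla\ell+\psi Y^2\\
&\quad+2uY\partial_tu-\partial_tu\,\nabla u\cdot\nabla\ell-\ell\,(\partial_tu)^2\\
&\quad+\Div\big(\mfe\nabla\ell-N\nabla u+\ell\,\partial_tu\,\nabla u\big)\;.
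\end{split}
\end{equation}
Since $|\nabla u|^2\le2\mfe$, the first three terms on the right add up to at least $\frac14(\mfe|\nabla\ell|^2+|N|^2)$.

Apply $\langle\cdot\rangle$ to \eqref{eq:key}. The left-hand side is $\lesssim M$ by \eqref{eq:ell}, because $|\psi Y|=\big||\nabla u|^2-\psi^2\big|\le2\mfe$. After an integration by parts, the last three terms on the right contribute at most
\[
\big\langle|\partial_tu||\nabla u||\nabla\ell|+\ell(\partial_tu)^2\big\rangle
+T^{-1/2}\big\langle\mfe|\nabla\ell|+|N||\nabla u|+\ell|\partial_tu||\nabla u|\big\rangle
\]
in absolute value. By Young's inequality and \eqref{eq:ell}, this is at most $\frac18\langle\mfe|\nabla\ell|^2+|N|^2\rangle+O(M)$. Consequently,
\begin{equation}\label{eq:N}
\big\langle|N|^2+\psi Y^2\big\rangle\lesssim M+\big\langle|uY\partial_tu|\big\rangle\lesssim M+M^{1/2}\langle u^2Y^2\rangle^{1/2}\;.
\end{equation}

Next, multiply \eqref{eq:Y} by $Y$. Using $Y\ge-\psi$, we get
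\[
\tfrac12\partial_tY^2+|\nabla Y|^2+4u^2Y^2\le2|N|^2+\Div(Y\nabla Y)\;.
\]
By \eqref{eq:modica}, we have $Y^2\le2\mfe+4\mre^{-4T}$. Applying $\langle\cdot\rangle$, and using $T^{-1/2}|Y||\nabla Y|\le|\nabla Y|^2+Y^2/T$, we obtain
\begin{equation}\label{eq:uY}
\langle u^2Y^2\rangle\lesssim\langle|N|^2\rangle+M\;.
\end{equation}
Since $\psi+u^2=1$, the bounds \eqref{eq:ell}, \eqref{eq:N} and \eqref{eq:uY} imply \eqref{eq:QM}.

\medskip\noindent
\textbf{Step 3: selection of times.}
Divide $[T,2T]$ into $\lceil\Lambda^2\rceil$ intervals of equal length. We have $T^{-3}\le\tilde\CE\lesssim T^{3/2}$, so $\tilde\CE$ drops by more than a factor $2$ on only $\lesssim\Lambda$ of them. These have total length $\lesssim T/\Lambda$. On each of the other intervals, $\int\CQ/\tilde\CE\,\mrd t\lesssim\Lambda$ by \eqref{eq:QM}. The integral over their union is thus $\lesssim\Lambda^3$. By Markov's inequality, the part of this union where $\CQ/\tilde\CE>\Lambda^4/T$ has measure $\lesssim T/\Lambda$.
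\end{proof}

Put $\eta'=\eta/10$, and fix a finite set $\CN$ of unit vectors that is $\eta'/4$-dense in the unit sphere.

\begin{lemma}\label{lem:extract}
Suppose that \eqref{eq:flat} holds at a time $t\in[T,2T]$. Then there exist $\theta\in\CN$ and a point $x$ with $|x|\le10\Lambda\sqrt T$ such that one of $u(t)$ and $-u(t)$ has a $(\theta,k)$-wall for every $k\in\Z^d\cap B_{\eta R/4}(x)$.
\end{lemma}

\begin{proof}
We drop $t$ from the notation. It is enough to find, for $u$ or for $-u$, such $\theta$ and $x$ and an $\eta$-Lipschitz function $g$ on $B^\theta_{11R}$ with
\begin{equation}\label{eq:goal}
|g(0)|\le12\Lambda\;,\qquad\int_{B^\theta_{11R}}Z\big(x+y+g(y)\theta\big)^2\,\mrd y\lesssim R^{d-3}\Lambda^{-3}\;.
\end{equation}
Indeed, for large $T$ and $|k-x|<\eta R/4$, a part of this graph is a $(\theta,k)$-wall.

Suppose first that $\CE\le T^{-2}$. Then $\int_{B_{\sqrt T}}\psi^2\lesssim T^{-2}$. Since $\nabla u$ is bounded, this forces $|u|\ge\frac12$ on $B_{12R}$. After a change of sign, we may assume that $u\ge\frac12$ there, so that $Z\le\psi$. By Fubini's theorem, \eqref{eq:goal} holds with $x=0$, any $\theta\in\CN$, and some constant $g\in[0,1]$.

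From now on we assume that $\CE>T^{-2}$, so that $\CQ\le2\Lambda^4\CE/T$. We write $\omega(A)=\int_A\omega$.

\medskip\noindent
\textbf{Step 1: the interfaces carry the energy.}
Let $\CK=\{|\sigma|\le1\}$. Testing \eqref{eq:AC} with $\omega u\psi$ gives
\[
\int\omega\big((3u^2-1)|\nabla u|^2+2u^2\psi^2\big)=\int\omega\,u\psi\,\partial_tu+\int u\psi\,\nabla\omega\cdot\nabla u\;.
\]
The right-hand side is at most $(2\CE\CQ)^{1/2}+T^{-1/2}\CE\le\CE/2$. Outside $\CK$ we have $u^2\ge\frac12$, so the bracket on the left is at least $\mfe$. On $\CK$, both the bracket and $\mfe$ are bounded. Hence
\begin{equation}\label{eq:core}
T^{-2}<\CE\lesssim\omega(\CK)\;.
\end{equation}

\medskip\noindent
\textbf{Step 2: pointwise bounds.}
Let $\bar\sigma=\chi*\hat\sigma$, so that $|\bar\sigma-\hat\sigma|\le2$ and $|\nabla^2\bar\sigma|\lesssim1$. Define
\[
\mfq(x)=T^{-20}+\int\mre^{-|x-x'|/\Lambda}\big(|N|^2+Y^2\big)(x')\,\mrd x'\;.
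\]
The function $\log\mfq$ is $\Lambda^{-1}$-Lipschitz, and by \eqref{eq:core}
\begin{equation}\label{eq:qmean}
\int\omega\,\mfq\lesssim\Lambda^d\CQ+T^{-18}\lesssim\Lambda^7T^{-1}\omega(\CK)\;.
\end{equation}
If $|\bar\sigma(x)|\le10\Lambda$, then $\hat\sigma=\sigma$ and $\psi\gtrsim\mre^{-2|\bar\sigma(x)|}$ on $B_1(x)$. Thus
\begin{equation}\label{eq:hess}
|\nabla^2\bar\sigma|\lesssim\mre^{2|\bar\sigma|}\mfq^{1/2}\qquad\text{where }|\bar\sigma|\le10\Lambda\;.
\end{equation}
We also have $\big||\nabla\sigma|-1\big|\le|Y|/\psi$. The Poincar\'e inequality for $\nabla\sigma$ on unit balls therefore gives
\[
\big||\nabla\bar\sigma|-1\big|\lesssim\mfq^{1/2}\qquad\text{on }\CK\;.
\]
By \eqref{eq:core} and \eqref{eq:qmean}, the set where $\mfq>\Lambda^{-1}$ or $|x|>10\Lambda\sqrt T$ has $\omega$-measure at most $\omega(\CK)/2$. So there is $\theta\in\CN$ for which
\[
\CK'=\big\{x\in\CK:|x|\le10\Lambda\sqrt T,\ |\nabla\bar\sigma(x)-\theta|\le\eta'/2\big\}
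\]
satisfies $\omega(\CK')\gtrsim\omega(\CK)$.

\medskip\noindent
\textbf{Step 3: a flat level set.}
Let $O$ be the open set $\{|\nabla\bar\sigma-\theta|<\eta'\}$. For $x\in\CK'$, let $\rho(x)\in(0,11R]$ be the largest radius $\rho$ for which there is a smooth function $\gamma_x$ on $B^\theta_\rho$, with $\gamma_x(0)=0$, such that
\[
p_x(y):=x+y+\gamma_x(y)\theta\in O\;,\qquad\bar\sigma(p_x(y))=\bar\sigma(x)\qquad\text{for all }y\in B^\theta_\rho\;.
\]
For fixed $y\in\theta^\perp$, the map $x\mapsto p_x(y)$ is, where defined, the time-one flow of the vector field
\[
y-\frac{y\cdot\nabla\bar\sigma}{\theta\cdot\nabla\bar\sigma}\,\theta
\]
on $O$. Multiplied by $\theta\cdot\nabla\bar\sigma$, this field is divergence free. Hence $x\mapsto p_x(y)$ is injective and has Jacobian in $[\frac12,2]$. It moves points by at most $22R\le\sqrt T$, so it changes $\omega$ by a bounded factor. By Fubini's theorem,
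\[
\int_{\CK'}\omega(x)\int_{B^\theta_{\rho(x)}}\mfq(p_x(y))\,\mrd y\,\mrd x\lesssim R^{d-1}\int\omega\,\mfq\;.
\]
In view of \eqref{eq:qmean}, we can fix $x\in\CK'$ such that, with $p=p_x$ and $\rho=\rho(x)$,
\begin{equation}\label{eq:leaf}
\int_{B^\theta_\rho}\mfq(p(y))\,\mrd y\lesssim R^{d-1}\Lambda^7T^{-1}=R^{d-3}\Lambda^{-3}\;.
\end{equation}

We claim that $\rho=11R$. Let $w=(\nabla\bar\sigma)\circ p$. Since $|\bar\sigma\circ p|\le3$, we have $|\nabla w|\lesssim\min\{1,(\mfq\circ p)^{1/2}\}$ by \eqref{eq:hess}. If $d=2$, the Cauchy--Schwarz inequality and \eqref{eq:leaf} show that the oscillation of $w$ is $\lesssim\Lambda^{-3/2}$. If $d=3$, let $\bar w$ be the mean of $w$ over the disc. We use the potential estimate \cite[Lemma~7.16]{GT} and split the integral at $|y-y'|=\Lambda^{-1}$:
\[
|w(y)-\bar w|\lesssim\int_{B^\theta_\rho}\frac{|\nabla w(y')|}{|y-y'|}\,\mrd y'\lesssim\Lambda^{-1}+\Lambda^{1/2}\Big(\int_{B^\theta_\rho}\mfq\circ p\Big)^{1/2}\lesssim\Lambda^{-1}\;.
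\]
In both cases $|w-\theta|\le\frac34\eta'$. The closure of the graph is thus a compact subset of $O$, and the implicit function theorem extends the graph to a larger radius. By the maximality of $\rho$, this proves the claim.

\medskip\noindent
\textbf{Step 4: moving into the positive phase.}
Let $K\ge1$ be a constant, to be chosen, and define $h$ on $B^\theta_{11R}$ by
\[
\mre^{-4h(y)}=K\mfq(p(y))\;.
\]
Then $h$ is $\Lambda^{-1}$-Lipschitz. By \eqref{eq:leaf} and the Lipschitz bound on $\log\mfq$, we have $T^{-20}\le\mfq\circ p\lesssim\Lambda^{-3}$. So $4\le h\le5\Lambda$ for large $T$.

Follow the ray $p(y)+\lambda\theta$, $\lambda\ge0$, for as long as $|\nabla\bar\sigma-\theta|\le2\eta'$ and $\bar\sigma\le h(y)+1$. On this segment $\bar\sigma$ increases at rate at least $\frac12$, starting from a value in $[-3,3]$. The segment thus has length at most $12\Lambda$, and $\mfq$ varies on it by a bounded factor. By \eqref{eq:hess}, the variation of $\nabla\bar\sigma$ along it is
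\[
\lesssim\mfq(p(y))^{1/2}\int_{-3}^{h(y)+1}\mre^{2|b|}\,\mrd b\lesssim K^{-1/2}\;,
\]
with constants independent of $K$. Fix $K$ so that this variation is at most $\eta'/2$. Then $|\nabla\bar\sigma-\theta|\le\frac32\eta'$ on the segment, which therefore reaches the level $h(y)+1$.

Let $x+y+g(y)\theta$ be the point of the segment at which $\bar\sigma=h(y)$. By the implicit function theorem, locally $g(y)=G(y,h(y))$ for a smooth function $G$ with $|\nabla_yG|\le4\eta'$ and $|\partial_hG|\le2$. So $g$ is $\eta$-Lipschitz, and $|g(0)|\le12\Lambda$. On its graph we have $\sigma\ge h-2$, that is,
\[
Z\big(x+y+g(y)\theta\big)^2\le\mre^8K\,\mfq(p(y))\;.
\]
Now \eqref{eq:goal} follows from \eqref{eq:leaf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
By Lemmas~\ref{lem:response} and~\ref{lem:flat} and Fubini's theorem,
\[
\int_T^{2T}\P\big(\text{\eqref{eq:flat} fails at time }t\big)\,\mrd t\lesssim T/\Lambda\;.
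\]
Hence, outside a set of times of measure $\lesssim T/\Lambda$, the bound \eqref{eq:flat} holds with probability at least $\frac12$. Fix such a time. When \eqref{eq:flat} holds, Lemma~\ref{lem:extract} provides $\gtrsim R^d$ pairs $(\theta,k)$, with $\theta\in\CN$ and $|k|\le11\Lambda\sqrt T$, for which $u(t)$ or $-u(t)$ has a $(\theta,k)$-wall. We take expectations, and use the invariance of the law under translations and under $u\mapsto-u$, to obtain
\[
R^d\lesssim(\Lambda\sqrt T)^d\sum_{\theta\in\CN}\P\big(W_t(\theta,0)\big)\;.
\]
Since $R/(\Lambda\sqrt T)=\Lambda^{-6}$, the result follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ be a large power of $2$, and let $t_0\in[T,2T]$ and $\theta$ be a time and a direction provided by Theorem~\ref{thm:walls}. Define $\theta_j$ and $k_{ij}$ as in Section~\ref{sec:det}. By the symmetries of the law of $u$, each event $W_{t_0}(\theta_j,k_{ij})$ has the same probability as $W_{t_0}(\theta,0)$. These events are increasing in $(\xi_k)_{k\in\Z^d}$, because $Z$ is a positive decreasing function of $u$. Harris' inequality gives
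\[
\P\Big(\bigcap_{i,j}W_{t_0}(\theta_j,k_{ij})\Big)\ge\P\big(W_{t_0}(\theta,0)\big)^{J^2}\gtrsim\Lambda^{-6dJ^2}\;.
\]
On this intersection, Theorem~\ref{thm:det} shows that $u\ge1-1/r$ on $B_{r/2}$ at time $t=t_0+25r^2$. For large $T$, we have $r/2>t^{1/2}(\log t)^{-6}$ and $1/r\le t^{-1/3}$. So \eqref{eq:pure} holds at time $t$.

Let $\CT$ consist of all times $t$ obtained in this way, as $T$ ranges over the large powers of $2$. Since $25r^2\le T/\Lambda$, the complement of $\CT$ has measure $\lesssim T/\log T$ in each dyadic interval $[T,2T]$, and hence in every interval $[T,2T]$ with $T\ge2$.

It remains to prove \eqref{eq:Llower}. Let $t\in\CT$ and let $B$ be the ball in \eqref{eq:pure}. We have $\E u(t,x)=0$, so $\E[u(t,x)u(t,y)]\ge0$ by Harris' inequality. The ball $B$ is covered by $\lesssim|B|$ integer translates of $[0,1]^d$. By translation invariance and \eqref{eq:pure},
\[
|B|\,L(t)^d\gtrsim\E\Big(\int_Bu(t,x)\,\mrd x\Big)^2\gtrsim|B|^2(\log t)^{-C}\;.
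\]
After increasing $C$, this is \eqref{eq:Llower}.
\end{proof}

\appendix

\section{Pointwise identities and bounds}

We use the notation of Section~\ref{sec:notation}, together with
\[
P=|\nabla\sigma|^2\;,\qquad\CL f=\psi^{-2}\Div(\psi^2\nabla f)=\Delta f-4u\,\nabla\sigma\cdot\nabla f\;.
\]

\begin{lemma}\label{lem:identities}
For $t>0$, the identities \eqref{eq:Z} and \eqref{eq:key} hold, and
\begin{align}
\partial_t\mfe&=-(\partial_tu)^2+\Div(\partial_tu\,\nabla u)\;,\label{eq:energy}\\
(\partial_t-\Delta)Y&=-2\psi|\nabla^2\sigma|^2-2Y(2u^2+\psi P)\;,\label{eq:Y}\\
(\partial_t-\CL)\ell&=|\nabla\ell|^2-2Y\;.\label{eq:elleq}
\end{align}
\end{lemma}

\begin{proof}
Multiplying \eqref{eq:AC} by $\partial_tu$ gives \eqref{eq:energy}. Substituting $u=\tanh\sigma$ in \eqref{eq:AC} gives
\begin{equation}\label{eq:sigma}
\partial_t\sigma=\Delta\sigma+2u(1-P)\;.
\end{equation}
Hence $(\partial_t-\Delta+4)Z=4Z(1-u)(1-P)$. This is \eqref{eq:Z}, because $1-u=2Z/(1+Z)$ and $|\nabla Z|^2=4Z^2P$.

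Differentiating \eqref{eq:sigma}, we get
\begin{equation}\label{eq:P}
(\partial_t-\CL)P=-2|\nabla^2\sigma|^2-4PY\;.
\end{equation}
We have $\nabla\psi=-2u\psi\nabla\sigma$ and $(\partial_t-\Delta)\psi=\psi(2\psi P-4u^2)$. So, for any smooth $f$,
\begin{equation}\label{eq:conj}
(\partial_t-\Delta)(\psi f)=\psi\,(\partial_t-\CL)f+(2\psi P-4u^2)\,\psi f\;.
\end{equation}
The choice $f=P-1$ gives \eqref{eq:Y}. Since $2\psi P-4u^2=2-6u^2+2Y$, the choice $f=v/\psi$ gives $(\partial_t-\CL)f=-2Yf$, which is equivalent to \eqref{eq:elleq}.

To prove \eqref{eq:key}, note that
\[
\tfrac12\psi^2\nabla P=N\nabla u\;,\qquad\mfe=\tfrac12\psi^2(1+P)\;,\qquad\partial_t(\psi Y)=\psi^2\partial_tP-4uY\partial_tu\;.
\]
Multiplying \eqref{eq:P} by $-\psi^2/2$, we obtain
\[
-\tfrac12\partial_t(\psi Y)=|N|^2+2|\nabla u|^2Y+2uY\partial_tu-\Div(N\nabla u)\;.
\]
We also have $\mfe\,\CL\ell=\Div(\mfe\nabla\ell)-N\nabla u\cdot\nabla\ell$. Thus, by \eqref{eq:energy} and \eqref{eq:elleq},
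\begin{align*}
\partial_t(\mfe\,\ell)&=\mfe|\nabla\ell|^2-N\nabla u\cdot\nabla\ell-2\mfe Y-\ell(\partial_tu)^2-\partial_tu\,\nabla u\cdot\nabla\ell\\
&\quad+\Div\big(\mfe\nabla\ell+\ell\,\partial_tu\,\nabla u\big)\;.
\end{align*}
The sum of the last two identities is \eqref{eq:key}, because $2|\nabla u|^2-2\mfe=\psi Y$.
\end{proof}

\begin{lemma}\label{lem:apriori}
The bounds \eqref{eq:modica} hold.
\end{lemma}

\begin{proof}
The inequality $Y\ge-\psi$ follows from the definition of $Y$. Since $2u^2+\psi P=1+u^2+Y$, equation \eqref{eq:Y} gives
\[
(\partial_t-\Delta)Y\le-2Y(1+Y)\qquad\text{where }Y>0\;.
\]
For $s>0$, the function $y(t)=(\mre^{2(t-s)}-1)^{-1}$ solves $y'=-2y(1+y)$ and tends to infinity as $t\downarrow s$. By the maximum principle, $Y\le y$ for $t>s$. Letting $s\downarrow0$, we find that $Y\le(\mre^{2t}-1)^{-1}\le2\mre^{-2t}$ for $t\ge1$.

By \eqref{eq:elleq}, it follows that $(\partial_t-\CL)\ell\ge-4\mre^{-2t}$ for $t\ge1$. Moreover $\ell(1,\cdot)\ge1$, because $v(1,\cdot)\ge\mre^{-4}$ and $\psi\le1$. The maximum principle gives $\ell\ge1-2\mre^{-2}>0$ for $t\ge1$.
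\end{proof}

\section{Facts on mean curvature flow}

Let $(\Gamma_s)$ be a smooth mean curvature flow of closed hypersurfaces in $\R^d$, with mean curvature $H$ and second fundamental form $A$. Besides comparison with spheres and hyperplanes, we use three standard facts, which can be found in \cite{Ecker}.

First, if $F$ is a smooth function of $(s,x)\in\R\times\R^d$, its restriction to the flow satisfies
\begin{equation}\label{eq:restrict}
(\partial_s-\Delta_{\Gamma_s})\big(F|_{\Gamma_s}\big)=(\partial_s-\Delta)F+\nabla^2F(\nu,\nu)\;.
\end{equation}
Second, if $w\ge0$ is continuous on the flow, and is smooth with $(\partial_s-\Delta_{\Gamma_s})w\le0$ for $s>0$, then the weighted form of Huisken's monotonicity formula \cite{Huisken} gives
\begin{equation}\label{eq:huisken}
w(s,y)\le(4\pi s)^{-(d-1)/2}\int_{\Gamma_0}w(0,x)\,\mre^{-|x-y|^2/4s}\,\mrd\mathcal H^{d-1}(x)\;,\qquad y\in\Gamma_s\;.
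\end{equation}
Third, the support function $b=x\cdot\nu$ satisfies
\begin{equation}\label{eq:support}
(\partial_s-\Delta_{\Gamma_s})b=|A|^2b-2H\;.
\end{equation}

\begin{lemma}\label{lem:star}
Let $d\in\{2,3\}$, and let $\Gamma_0\subset B_{2R}$ be a smooth radial graph over the unit sphere with $x\cdot\nu\ge R/2$. Then its mean curvature flow is smooth for $s\in[0,R^2/32]$.
\end{lemma}

\begin{proof}
Since $H^2\le2|A|^2$, the right-hand side of \eqref{eq:support} is at least $-2/b$ where $b>0$. By the maximum principle, $b\ge(R^2/4-4s)^{1/2}>R/3$ for as long as the flow is smooth and $s\le R^2/32$. The flow also stays in $B_{2R}$. It therefore remains a radial graph, whose radius lies in $[R/3,2R]$ and has uniformly bounded gradient. The radius then solves a uniformly parabolic quasilinear equation on the sphere, so all its derivatives stay bounded; see also the interior estimates of \cite{EH}. Hence no singularity forms up to time $R^2/32$.
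\end{proof}

\end{document}
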